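\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[SRB measures without partial hyperbolicity]{SRB Measures for Attractors in Banach Spaces without Partial Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{SRB measure, infinite dimensional dynamical systems, Lyapunov exponents, Yomdin theory, absolute continuity, observable sets}

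\begin{abstract}
We construct SRB measures for $C^r$ maps of a Banach space with a compact attractor, assuming neither an invariant splitting nor injectivity. Let $R$ be the growth rate of the derivative. We show that (i) if a positive measure subset of a $k$-dimensional disc is expanded at a rate above $R/r$, and no invariant measure has more than $k$ positive exponents, then there is an SRB measure, and for $C^\infty$ maps this criterion is also necessary; (ii) if the remaining exponents are negative, then almost every such point lies in the basin of an SRB measure, and a finiteness theorem holds; (iii) the same is true for semiflows; (iv) the threshold $R/r$ is sharp for every $k$. For uniformly hyperbolic attractors we prove finiteness, uniqueness and mixing without H\"older continuity of the splitting.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the existence of SRB measures for dissipative systems in infinite dimensions, and with the orbits that these measures describe. The problem goes back to Eckmann and Ruelle \cite{ER}. An SRB measure is an invariant measure that has a positive Lyapunov exponent and is absolutely continuous along unstable manifolds. The hope is that such a measure exists whenever exponential instability is seen on a non-negligible set of initial conditions.

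In finite dimensions, most constructions start from an invariant splitting of the tangent bundle. This is so in the work of Sinai, Ruelle and Bowen, and in its extensions to partially hyperbolic systems \cite{PS,BV,ABV,LiuLu,BuY}. Viana \cite{Vi} conjectured that nonzero exponents at almost every point should suffice.

For $C^r$ surface diffeomorphisms, Burguet \cite{Bu2} proved that almost every point with exponent above $R/r$ lies in the basin of an SRB measure, where $R$ is the growth rate of the derivative; see also \cite{BCS1}. Delplanque \cite{De} did the same for one dimensional maps. The strongest result we know in higher dimensions is that of Ben Ovadia and Burguet \cite{BB}. It concerns diffeomorphisms of closed manifolds with $k$ expanding directions. Its threshold is $3k^2R'/(r-1)$, where $R'\ge R$ also measures the growth of $Df^{-n}$.

In infinite dimensions, Lu, Wang and Young \cite{LWY} found SRB measures for periodically forced parabolic equations near a Hopf bifurcation. Lian, Liu and Lu \cite{LLL1} treated injective $C^2$ maps of a Hilbert space with injective derivative. They proved existence when the attractor has a continuous splitting into a uniformly expanded and a non-expanded bundle, and they later extended this to Banach spaces \cite{LLL2}. They also proved countability and observability of hyperbolic SRB measures. For uniformly hyperbolic attractors with a H\"older splitting, they proved finiteness under a non-wandering hypothesis, and uniqueness under topological mixing. Blumenthal and Young \cite{BY1,BY2} established the entropy characterization of SRB measures and the absolute continuity of stable laminations in Banach spaces, also for injective maps.

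We remove both the splitting and the injectivity. The finite dimensional result of \cite{BB} does not transfer as it stands, because for the maps generated by parabolic equations the inverse derivative is unbounded, so that $R'=\infty$. Our argument uses no lower bound on $Df$.

For a smooth $k$-dimensional disc $\sigma$, let $\lambda(\sigma,t)$ be the mean rate at which the least expanded tangent direction at $\sigma(t)$ grows (Definition \ref{D:rate}). For a curve this is the usual upper Lyapunov exponent. The following summarizes the results of Section \ref{S:setting}.

\medskip
\noindent{\bf Theorem.} {\it Let $f$ be a $C^r$ map, $1<r\le\infty$, of a separable Banach space, with a compact attractor $\Lambda$ on which $Df$ is quasi-compact. Write $\lambda_1\ge\lambda_2\ge\cdots$ for the exponents of an ergodic measure on $\Lambda$.
\begin{itemize}
\item[(i)] {\bf Existence:} Suppose $\lambda_{k+1}\le0$ for all ergodic measures. If $\lambda(\sigma,\cdot)>R/r$ on a set of positive measure for some $k$-disc $\sigma$, then there is an ergodic SRB measure with $k$ positive exponents. For $r=\infty$ the converse holds.
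\item[(ii)] {\bf Observability:} Suppose $\lambda_{k+1}<0$ for all ergodic measures. Then, on every $k$-disc, almost every point with $\lambda(\sigma,t)>R/r$ lies in the basin of a hyperbolic SRB measure.
\item[(iii)] {\bf Finiteness:} In (ii), finitely many measures account for the points whose rate, measured on a fixed time scale, exceeds a given $\chi>R/r$.
\item[(iv)] {\bf Semiflows:} Parts (ii) and (iii) hold for semiflows with $\lambda_{k+2}<0$.
\item[(v)] {\bf Hyperbolic attractors:} Along a dominated splitting, $R/r$ can be replaced by $0$. A uniformly hyperbolic attractor has finitely many ergodic SRB measures. It has only one if it is transitive, and this measure is mixing if the attractor is topologically mixing.
\item[(vi)] {\bf Sharpness:} For no $k$ and no finite $r$ can $R/r$ be lowered.
\end{itemize}}

\medskip
\noindent{\bf Remark.} Closed manifolds are a special case of our setting. There the theorem lowers the threshold of \cite{BB} to its optimal value, and it allows non-invertible maps with critical points. For surface diffeomorphisms, finiteness goes back to Buzzi, Crovisier and Sarig \cite{BCS2}; in higher dimensions the question is raised in \cite{BB}.

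One would like to replace $\lambda(\sigma,t)$ by the growth rate of the smallest singular value of $D(f^n\sigma)(t)$. We show in Section \ref{S:examples} that this is impossible for $k=2$, even for $C^\infty$ diffeomorphisms. The same example refutes a conjecture of Burguet in the form recorded in \cite{BB}. We do not verify the expansion hypothesis for any particular equation, and our results on basins allow no zero exponent other than that of a flow.

The idea of using Yomdin's reparametrizations \cite{Yo,Gr} to find a positive density of times at which a disc has bounded geometry is taken from \cite{Bu2,BB}. What is new is the subdivision in Proposition \ref{P:sub}. It follows the smallest singular value of a chart instead of its volume, and it has uniformly bounded distortion. This lets us treat the charts like Dolgopyat's standard pairs and apply martingale arguments to individual orbits.

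Section \ref{S:setting} contains the definitions and the precise statements. Existence is proved in Section \ref{S:exist}. Basins, finiteness and semiflows are treated in Section \ref{S:basins}, and dominated splittings in Section \ref{S:dom}. Section \ref{S:examples} gives the examples. The appendix collects the facts on Lyapunov norms and unstable manifolds that we need.

\section{Settings and Main Results}\label{S:setting}

Let $X$ be a separable real Banach space, and let $f$ be a $C^r$ map from an open subset of $X$ to $X$, with $1<r\le\infty$. For finite $r$ we write $r=d+\alpha$ with $d\in\mathbb N$ and $0<\alpha\le1$, and $C^r$ means that $D^df$ is locally $\alpha$-H\"older. Put $\beta=\min\{1,r-1\}$. Our standing assumptions are:
\begin{itemize}
\item[C1)] $\Lambda$ is compact, $f(\Lambda)=\Lambda$, and $\Lambda$ has a neighborhood $U$ such that every backward orbit contained in $U$ is contained in $\Lambda$.
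\item[C2)] $\limsup_n\frac1n\log\|Df^n_x\|_\kappa<0$ for all $x\in\Lambda$, where $\|\cdot\|_\kappa$ is the Kuratowski measure of noncompactness.
\end{itemize}
Both follow from the assumptions of \cite{LLL1}. A self-map of a closed manifold is included: embed the manifold in $\R^N$ and compose the map with a tubular retraction. We set
\[
R=\lim_{n\to\infty}\frac1n\log^+\max_{x\in\Lambda}\|Df^n_x\|,\qquad R/\infty=0 .
\]
For a linear map $A$ let $m(A)=\inf_{|v|=1}|Av|$. We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm, and $Q=[0,1]^k$.

Let $\hat\Lambda$ be the compact space of backward orbits $\hat x=(x_j)_{j\le0}$ in $\Lambda$, and let $\hat f$ be the induced homeomorphism. Every invariant probability measure $\mu$ on $\Lambda$ has a unique invariant lift $\hat\mu$. Its exponents $\lambda_1\ge\lambda_2\ge\cdots$ are listed with multiplicity. If the list is finite, we complete it with the index of compactness, which is negative by C2). We call $\mu$ {\bf hyperbolic} if no exponent vanishes. For $\hat\mu$-a.e.\ $\hat x$ the set
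\[
W^u(\hat x)=\Big\{\hat y\in\hat\Lambda:\ \limsup_{n\to\infty}\tfrac1n\log|y_{-n}-x_{-n}|<0\Big\}
\]
is a $C^r$ manifold whose dimension is the number of positive exponents (Proposition \ref{P:pesin}).

\begin{definition}\label{D:SRB}
An invariant measure $\mu$ with $\lambda_1>0$ almost everywhere is an {\bf SRB measure} if $\hat\mu(Z)=0$ for every Borel set $Z$ that meets $W^u(\hat x)$ in a Lebesgue null set for $\hat\mu$-a.e.\ $\hat x$.
\end{definition}

The definition in \cite{LLL1} asks for absolutely continuous conditional measures on all measurable partitions subordinate to $W^u$. In that setting such partitions exist \cite{BY1}, so it implies Definition \ref{D:SRB}. The measures that we construct satisfy both definitions (Lemma \ref{L:gibbs}).

The {\bf empirical measures} of a point $x$ are the weak accumulation points of $\frac1n\sum_{i<n}\delta_{f^ix}$. The {\bf basin} $B(\mu)$ is the set of points for which this sequence converges to $\mu$.

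\begin{definition}\label{D:rate}
A {\bf $k$-disc} is a $C^r$ map $\sigma:Q\to X$ such that $\max_t\dist(f^n\sigma(t),\Lambda)\to0$. Let $E_n(t)$ be the range of $D(f^n\sigma)(t)$. If $\dim E_n(t)=k$ for all $n$, set
\[
\lambda^{(p)}(\sigma,t)=\limsup_{n\to\infty}\frac1{np}\sum_{i<n}\log m\big(Df^p_{f^{ip}\sigma(t)}|_{E_{ip}(t)}\big),\qquad
\lambda(\sigma,t)=\sup_{p\ge1}\lambda^{(p)}(\sigma,t).
\]
Otherwise set these numbers equal to $-\infty$.
\end{definition}

Since $m$ is supermultiplicative and the summands are bounded above, we have $\lambda^{(pq)}\ge\lambda^{(p)}$. For $k=1$, all these numbers equal $\limsup\frac1n\log|(f^n\sigma)'(t)|$.

The next notion is a version of the generalized $u$-Gibbs measures of \cite{BB}.

\begin{definition}\label{D:gibbs}
An {\bf unstable $k$-disc of rate $\chi>0$} is a map $\hat\psi:Q\to\hat\Lambda$ such that $\psi:=\hat\psi(\cdot)_0$ is $C^1$ and has rank $k$ somewhere, and
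\[
\sup_{n\ge0}\ e^{n\chi}\,\mathrm{Lip}\,\hat\psi(\cdot)_{-n}<\infty .
\]
We topologize these discs by uniform convergence of $\hat\psi$ together with $C^1$ convergence of $\psi$. An ergodic measure $\mu$ is {\bf $k$-Gibbs} (of rate $\chi$) if
\begin{equation}\label{E:gibbs}
\hat\mu\ \ge\ \int\hat\psi_*\Leb\ dP(\hat\psi)
\end{equation}
for some nonzero Borel measure $P$ on such discs. We call $P$ a {\bf witness}.
\end{definition}

\begin{theorem}\label{T:exist}
{\rm(a)} Let $\sigma$ be a $k$-disc and let $\chi>R/r$. For a.e.\ $t$ with $\lambda(\sigma,t)>\chi$, the point $\sigma(t)$ has an empirical measure, a positive proportion of whose ergodic components are $k$-Gibbs of rate $\chi$. Each of these components has $\lambda_k\ge\chi$, and it is an SRB measure if $\lambda_{k+1}\le0$.

{\rm(b)} Conversely, let $\mu$ be an ergodic SRB measure with exactly $k$ positive exponents, and let $\chi<\lambda_k(\mu)$. Then there is a $k$-disc $\sigma$ in $\Lambda$ such that $\sigma(t)\in B(\mu)$ and $\lambda(\sigma,t)>\chi$ for a positive measure set of $t$.
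\end{theorem}

\begin{theorem}\label{T:basin}
{\rm(a)} Let $\sigma$ be a $k$-disc. For a.e.\ $t$ the following holds. Suppose that $\lambda(\sigma,t)>R/r$, and that for every empirical measure of $\sigma(t)$, the $k$-Gibbs ergodic components have $\lambda_{k+1}<0$, apart from a null set of components. Then $\sigma(t)$ lies in the basin of an ergodic hyperbolic SRB measure with exactly $k$ positive exponents.

{\rm(b)} There are at most countably many ergodic hyperbolic SRB measures. If $\mu$ is one of them and has $k$ positive exponents, then $B(\mu)$ is observable: it has positive measure in each member of a nonempty open set of affine $k$-planes.
\end{theorem}

\begin{theorem}\label{T:finite}
Suppose that every $k$-Gibbs measure has $\lambda_{k+1}<0$. Let $p_0\ge1$ and $\chi>R/r$. Then there are finitely many ergodic hyperbolic SRB measures whose basins together contain $\sigma(t)$, for every $k$-disc $\sigma$ and a.e.\ $t$ with $\lambda^{(p_0)}(\sigma,t)>\chi$.
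\end{theorem}

By a {\bf smooth semiflow} we mean a semiflow $\phi^s$ with $\phi^s\Lambda=\Lambda$ and $\phi^1=f$, such that $(s,x)\mapsto\phi^s(x)$ is $C^1$ for $s>0$. For a semiflow, ergodicity and basins refer to continuous time.

\begin{theorem}\label{T:flow}
For a smooth semiflow, Theorems \ref{T:basin}{\rm(a)} and \ref{T:finite} hold with $\lambda_{k+2}<0$ in place of $\lambda_{k+1}<0$. The measures obtained are ergodic SRB measures of the semiflow, with $k$ positive exponents and a simple zero exponent.
\end{theorem}

\begin{cor}\label{C:curve}
Let $r=\infty$. Suppose that $\lambda_2<0$ for all ergodic measures, or that $f$ comes from a smooth semiflow and $\lambda_3<0$ for all ergodic measures. Then, on every $1$-disc $\sigma$, almost every point with $\limsup\frac1n\log|(f^n\sigma)'(t)|>0$ lies in the basin of an SRB measure. For each $\chi>0$, only finitely many ergodic SRB measures have $\lambda_1>\chi$.
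\end{cor}

The corollary applies, for instance, if $Df$ contracts areas on $\Lambda$, or if the semiflow contracts three dimensional volumes there.

A {\bf dominated splitting} is a splitting $X=E_x\oplus F_x$, $x\in\Lambda$, with $\dim E_x=k$ and norm continuous projections $\pi_x$ onto $E_x$, such that $Df_xE_x=E_{fx}$, $Df_xF_x\subset F_{fx}$ and
\[
\sup_{x\in\Lambda}\ \|Df^n_x|_{F_x}\|\,/\,m(Df^n_x|_{E_x})\longrightarrow0 .
\]
A $k$-disc is {\bf aligned} at $t$ if all $E_n(t)$ have dimension $k$ and there are $z_n\in\Lambda$ with $|f^n\sigma(t)-z_n|\to0$ and $\|(I-\pi_{z_n})|_{E_n(t)}\|\to0$. We say that $\Lambda$ is {\bf uniformly hyperbolic} if, in addition, some iterate of $Df$ uniformly expands $E$ and uniformly contracts $F$.

\begin{theorem}\label{T:dom}
Suppose that $\Lambda$ has a dominated splitting, and let $r>1$ be arbitrary.
\begin{itemize}
\item[(a)] Theorems \ref{T:exist}--\ref{T:flow} hold with $0$ in place of $R/r$, for the points $t$ at which $\sigma$ is aligned.
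\item[(b)] If $E$ is uniformly expanded and $\lambda_{k+1}\le0$ for all ergodic measures, then there is an SRB measure.
\item[(c)] If $\Lambda$ is uniformly hyperbolic, then there are finitely many ergodic SRB measures, and their basins contain almost every aligned point of every $k$-disc. If $f|_\Lambda$ is transitive, the SRB measure is unique. If $f|_\Lambda$ is topologically mixing, this measure is mixing.
\end{itemize}
\end{theorem}

Part (b) contains the existence theorems of \cite{LLL1,LLL2}. Part (c) removes the H\"older, non-wandering and injectivity assumptions from the finiteness and uniqueness theorems of \cite{LLL1}.

\begin{remark}
For a diffeomorphism of a closed manifold, the $k$-th exponent of \cite{BB} is built from $\|\wedge^kDf^n\|$ and the norms $\|\wedge^sDf^p\|$, $s<k$. One has $m(A|_E)\ge|\det A|_E|/\|\wedge^{k-1}A\|$, and almost every $k$-plane realizes the upper growth rate of $\|\wedge^kDf^n_x\|$. By Fubini's theorem, if that exponent exceeds $\chi$ on a set of positive volume, then $\lambda(\sigma,\cdot)>\chi$ on a positive measure subset of some $k$-disc. So the expansion hypothesis of \cite{BB} implies ours.
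\end{remark}

\section{Proof of Theorem \ref{T:exist}}\label{S:exist}

A {\it tiling} is a countable family of $C^1$ embeddings $Q\to Q$ whose images have disjoint interiors and cover almost all of $Q$.

\subsection{Reparametrization of polynomial graphs}

A semialgebraic set or map has {\it bounded complexity} if the number and degrees of the polynomials describing it are bounded in terms of the dimensions and of $d$. In this subsection $C$ denotes constants depending only on these data and on the number $c_0$ below.

We use the following standard facts \cite{YC}. Bounded complexity is preserved by Boolean operations, closures and projections. A set of bounded complexity has at most $C$ connected components. If it lies in a unit cube and has dimension at most $i$, then its $i$-dimensional volume is at most $C$. A surjection of bounded complexity has a section of bounded complexity.

We also use the Yomdin--Gromov lemma \cite{Gr,PW,BN}: {\it a subset of $[0,1]^n$ of dimension $k$ and bounded complexity is the union of the images of at most $C$ semialgebraic $C^{d+1}$ maps $(0,1)^k\to[0,1]^n$ of bounded complexity, whose partial derivatives of orders $1,\dots,d+1$ are bounded by $1$.}

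The first lemma is a form of the Vitushkin--Ivanov inequality; see \cite{YC}.

\begin{lemma}\label{L:cover}
Let $Z\subset\R^n$ be a bounded set of bounded complexity. Some translate of the unit grid has at most $C\sum_I\Leb_{|I|}(\pi_IZ)$ closed cubes meeting $Z$. Here $\pi_I$ runs over the coordinate projections, and the term $I=\emptyset$ is $1$.
\end{lemma}

\begin{proof}
If a cube meets $Z$, take a face of least dimension that meets $Z$, and let $\Pi$ be its affine hull. Then $Z$ misses the relative boundary of the face, so the face contains a connected component of $Z\cap\Pi$. Each such component is counted by at most $2^n$ cubes, and each $\Pi$ has at most $C$ components.

For the grid through $a$, the planes $\Pi$ that fix the coordinates in $I$ and meet $Z$ correspond to the points of $\pi_IZ\cap(\pi_Ia+\mathbb Z^I)$. The average of their number over $a\in[0,1]^n$ is $\Leb_{|I|}(\pi_IZ)$.
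\end{proof}

Applying the lemma to $s^{-1}Z$, we see that if $Z\subset Q$ has bounded complexity and dimension less than $k$, then
\begin{equation}\label{E:tube}
\Leb\{u\in Q:\dist(u,Z)<s\}\le Cs .
\end{equation}

\begin{lemma}\label{L:poly}
Let $c_0>0$, let $T:\R^k\to\R^n$ be a polynomial map of degree at most $d$, and put $\Gamma(u)=(u,T(u))$. Suppose that $J:=\det(D\Gamma^*D\Gamma)^{1/2}\le e^M$ on $Q$, with $M\ge1$. Then there are a tiling by $C^{d+1}$ maps $\vartheta$ and numbers $\delta(\vartheta)\in(0,1]$ such that
\begin{itemize}
\item[(a)] $\|D^j(\Gamma\vartheta)\|\le c_0$ for $1\le j\le d+1$, and $m(D(\Gamma\vartheta))\ge\delta(\vartheta)$ on $Q$;
\item[(b)] $\log|\det D\vartheta|$ has Lipschitz constant at most $Ce^M$;
\item[(c)] $\sum_\vartheta\delta(\vartheta)^{-1/4}\sup|\det D\vartheta|\le CM$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: level sets of $J$.} All singular values of $D\Gamma$ are at least $1$. Hence $J\ge1$ and $\|\wedge^iD\Gamma\|\le J$ for $i\le k$. For each integer $l\in[0,M]$ let $S_l=\{u\in Q:e^l\le J<e^{l+1}\}$.

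If $|I|>k$, then $\pi_I\Gamma(S_l)$ is null. If $|I|=i\le k$, a section of $\pi_I\Gamma|_{S_l}$ gives a subset of $S_l$ of bounded complexity and dimension at most $i$, with the same image. Its $i$-volume is at most $C$, so the area formula gives $\Leb_i(\pi_I\Gamma(S_l))\le Ce^l$. By Lemma \ref{L:cover}, half-open unit cubes cut $\Gamma(S_l)$ into at most $Ce^l$ disjoint pieces of bounded complexity.

{\it Step 2: injective parametrizations.} Discard the pieces of dimension less than $k$, and apply the Yomdin--Gromov lemma to each remaining piece. The resulting maps have the form $\varphi=\Gamma\tau$ with $\tau:(0,1)^k\to S_l$.

Choose a section of the surjection from the disjoint union of their domains onto the piece. This gives subsets of the domains on which the maps $\tau$ are injective and have disjoint images. Pass to the interiors of these subsets, and remove the critical points of $\tau$. By Sard's theorem only a null subset of $S_l$ is lost.

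We obtain at most $Ce^l$ pairs $(\varphi,O)$. In each pair $O$ is open and has bounded complexity, and $\tau|_O$ is a diffeomorphism onto its image. These images are disjoint and cover almost all of $S_l$.

{\it Step 3: a Whitney decomposition.} Fix a pair $(\varphi,O)$. Put
\[
\rho(u)=\min\{\dist(u,\partial O),\,m(D\varphi(u))\}\quad\text{on }O,
\]
and $\rho=0$ elsewhere. This function is $C$-Lipschitz and is positive exactly on $O$. Let $c_1<1$ be small. Take the maximal closed dyadic cubes $I$ whose side satisfies $|I|\le c_1\min_I\rho$. They cover $O$, and maximality gives $\max_I\rho\le C|I|$.

Let $a_I:Q\to I$ be the homothety, and put $\vartheta=\tau a_I$ and $\delta(\vartheta)=|I|^2$. These maps, taken over all pairs and all $l$, form a tiling. Property (a) holds if $c_1$ is small. Next, $m(D\varphi)\le e^Mm(D\tau)$, so the gradient of $\log|\det D\vartheta|$ is at most $C|I|/m(D\tau)\le Ce^M$. This is (b).

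For (c), note that the Jacobian of $\varphi$ equals $(J\circ\tau)|\det D\tau|$ and is at most $Cm(D\varphi)$. Moreover $m(D\varphi)$ varies by a bounded factor on each $I$. The cubes of one pair therefore contribute at most
\[
Ce^{-l}\sum_I|I|^{k-\frac12}\sup_Im(D\varphi)\le Ce^{-l}\int_O\rho^{-\frac12}m(D\varphi)\,du\le Ce^{-l}\int_O\big(1+\dist(u,\partial O)^{-\frac12}\big)du .
\]
By \eqref{E:tube} this is at most $Ce^{-l}$. Summing over the pairs and over $l$ proves (c).
\end{proof}

\subsection{Subdivision of charts}

For $p\ge1$ and $\chi>0$ we write
\[
g=f^p,\qquad \eta=e^{-p\chi},\qquad L=1+\max_\Lambda\|Dg\| .
\]

\begin{prop}\label{P:sub}
Let $\chi>R/r$. There is $C_*$ such that, for every large $p$, there are numbers $\eps\in(0,1)$ and $H$, and a class $\mc C$ of maps $\psi:Q\to X$, called {\bf charts}, with the following properties. Charts satisfy $\|D\psi\|\le1$ and $[D\psi]_\beta\le1$. They take values in a neighborhood of $\Lambda$ on which $\|Dg\|\le L$ and $Df,\dots,Df^p$ are bounded. Moreover:
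\begin{itemize}
\item[(a)] If $\sigma$ is a $k$-disc and $t\in\mathrm{int}\,Q$, then $g^n\sigma a\in\mc C$ for some $n$ and some affine embedding $a:Q\to Q$ with $t\in\mathrm{int}\,a(Q)$.
\item[(b)] Each $\psi\in\mc C$ has a tiling $\Theta(\psi)$ whose members $\theta$ satisfy
\[
g\psi\theta\in\mc C,\qquad\|D\theta\|\le\eta,\qquad[\log|\det D\theta|]_\beta\le H .
\]
\item[(c)] There are numbers $\delta(\theta)\in(0,1]$ with $\sum_{\theta\in\Theta(\psi)}\delta(\theta)^{-1/4}\sup|\det D\theta|\le C_*p$ and
\[
m\big(D(g\psi\theta)(u)\big)\ge\delta(\theta)\min\big\{\eps,\ \eta\,m\big(D(g\psi)(\theta u)\big)\big\}\qquad(u\in Q).
\]
\end{itemize}
\end{prop}

\begin{proof}
If $r=\infty$, replace it by a finite $r$ with $R/r<\chi$. In this proof $C$ and $c$ depend only on $k$ and $r$. Let $\|\psi\|_r$ be the maximum of $\|D^j\psi\|_\infty$, $1\le j\le d$, and $[D^d\psi]_\alpha$. Take $p$ so large that $2L\eta^r\le1$, which is possible because $r\chi>R$.

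Let $\mc C$ consist of the maps $\psi$ with $\|\psi\|_r\le\eps$ such that all the sets $g^n\psi(Q)$, $n\ge0$, lie within $\eps$ of $\Lambda$. Then (a) is clear. By compactness, $g$ has uniform $C^r$ bounds on small balls centered on $\Lambda$. The chain rule gives $\|g\psi\|_r\le L\eps+O_p(\eps^{1+\alpha})$. We choose $\eps$ so small that this is at most $2L\eps$, and that the bounds preceding (a) hold.

Cut $Q$ into $N^k$ equal cubes, where $N=\lceil1/\eta\rceil$. Let $a$ be the homothety of $Q$ onto one of them, and put $h=\eps^{-1}g\psi a$. Then $[D^dh]_\alpha\le2LN^{-r}\le1$. So the Taylor polynomial $T$ of $h$ of degree $d$ at $0$ satisfies $\|h-T\|_r\le C$ and $\|DT\|\le CL$ on $Q$.

The map $T-T(0)$ takes values in a subspace of $X$ of dimension at most $\binom{k+d}{d}$. By John's theorem this subspace is Euclidean up to a factor $C$. We may therefore apply Lemma \ref{L:poly}, with $M=C+k\log L=O(p)$. Let $\Theta(\psi)$ consist of all the maps $\theta=a\vartheta$ obtained in this way.

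Lemma \ref{L:poly}(a) bounds the derivatives of both $\vartheta$ and $T\vartheta$. Hence
\[
\|h\vartheta\|_r\le\|T\vartheta\|_r+\|(h-T)\vartheta\|_r\le Cc_0 .
\]
Fix $c_0\le1$ with $Cc_0\le1$. Then $g\psi\theta=\eps h\vartheta\in\mc C$ and $\|D\theta\|\le1/N\le\eta$. The distortion bound follows from Lemma \ref{L:poly}(b). This proves (b).

Let $v\in\R^k$ and $w=D\vartheta(u)v$. By Lemma \ref{L:poly}(a) and the bound $\|Dh-DT\|\le C$,
\[
|w|+|Dh\,w|\ge c\,\delta(\vartheta)|v| ,
\]
where $Dh$ is evaluated at $\vartheta u$. Since $m(Dh)|w|\le|Dh\,w|$, it follows that
\[
m(D(h\vartheta)(u))\ge\tfrac c2\,\delta(\vartheta)\min\{1,m(Dh)\}.
\]
Now $\eps\,m(Dh)=N^{-1}m(D(g\psi))$ and $N^{-1}\ge\eta/2$. So the inequality in (c) holds with $\delta(\theta)=\frac c4\delta(\vartheta)$. Finally $\det D\theta=N^{-k}\det D\vartheta$, and there are $N^k$ choices of $a$. The bound on the sum therefore follows from Lemma \ref{L:poly}(c).
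\end{proof}

\subsection{Empirical measures}\label{SS:emp}

Fix $p_0\ge1$ and $R/r<\chi<\chi'$. Choose a multiple $p$ of $p_0$ for which Proposition \ref{P:sub} holds and
\begin{equation}\label{E:p}
4\log(C_*p)\le\tfrac12p(\chi'-\chi).
\end{equation}
By Proposition \ref{P:sub}(a), countably many charts $g^n\sigma a$ account for almost every point of a given disc. Passing to such a chart does not change the empirical measures of a point, nor the value of $\lambda^{(p)}$ when that value is finite. We may thus work with a disc $\psi_0\in\mc C$.

For a.e.\ $t\in Q$, define $\theta_n$, $\psi_n$ and $t_n$ inductively by $t_0=t$ and
\[
\theta_{n+1}\in\Theta(\psi_n),\qquad t_n=\theta_{n+1}(t_{n+1}),\qquad\psi_{n+1}=g\psi_n\theta_{n+1}.
\]
Then $\psi_n(t_n)=g^n\psi_0(t)$. We regard $(Q,\Leb)$ as a probability space, and we let $\mc F_n$ be generated by $\theta_1,\dots,\theta_n$. Given $\mc F_n$, the density of $t_n$ is proportional to $|\det D(\theta_1\cdots\theta_n)|$. By Proposition \ref{P:sub}(b), the logarithm of this density oscillates by at most $H\sum_{i\ge0}(\sqrt k\,\eta^i)^\beta$. Hence there is a constant $\Delta$ such that
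\begin{equation}\label{E:density}
\text{the conditional density of $t_n$ given $\mc F_n$ is at least $1/\Delta$ on $Q$.}
\end{equation}

\begin{lemma}\label{L:good}
There is $c_*>0$, independent of $\psi_0$, with the following property. For a.e.\ $t$ with $\lambda^{(p)}(\psi_0,t)>\chi'$, the set of $n$ with $m(D\psi_n(t_n))\ge\eps/L$ has upper density at least $c_*$.
\end{lemma}

\begin{proof}
Summing over all words $\theta_1,\dots,\theta_N$, we get from Proposition \ref{P:sub}(c)
\[
\int_Q\prod_{n=1}^N\delta(\theta_n)^{-1/4}\,dt\le(C_*p)^N .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\log\frac1{\delta(\theta_n)}\le4\log(C_*p).
\]

Put $w_n=m(D\psi_n(t_n))\in(0,1]$ and $m_n=m(Dg|_{E_{np}(t)})\le L$. By Proposition \ref{P:sub}(c),
\[
w_{n+1}\ge\delta(\theta_{n+1})\min\{\eps,\eta m_nw_n\}.
\]
The minimum equals $\eta m_nw_n$ if $w_n<\eps/L$, and it is always at least $(\eps/L)\eta m_nw_n$. Let $G_N$ be the number of $n<N$ with $w_n\ge\eps/L$. Multiplying these inequalities and using $w_N\le1$, we find
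\[
G_N\log\frac L\eps\ \ge\ \log w_0+\sum_{n<N}(\log m_n-p\chi)+\sum_{n=1}^N\log\delta(\theta_n).
\]
By \eqref{E:p}, the lemma holds with $c_*=p(\chi'-\chi)/(2\log(L/\eps))$.
\end{proof}

\begin{prop}\label{P:limit}
There are $c>0$ and a compact set $\mc G$ of unstable $k$-discs of rate $\chi$, both independent of $\psi_0$, with the following property. For a.e.\ $t$ with $\lambda^{(p_0)}(\psi_0,t)>\chi'$, there are an empirical measure $\mu$ of $\psi_0(t)$ and a measure $P$ on $\mc G$, of mass at least $c$, that satisfy \eqref{E:gibbs}. Moreover, if $\hat\psi\in\supp P$, then $\psi$ is a $C^1$ accumulation point of the charts $\psi_n$ attached to $t$.
\end{prop}

\begin{proof}
The set $Y=\Lambda\cup\bigcup_jf^j\psi_0(Q)$ is compact. Record the past of $\psi_n$ in the map $\hat\psi_n:Q\to Y^{-\mathbb N_0}$ defined by
\[
\hat\psi_n(u)_{-j}=f^{np-j}\psi_0\theta_1\cdots\theta_n(u)\qquad(0\le j\le np).
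\]
The remaining coordinates are set equal to one fixed element of $\Lambda$. If $j=ip-s\le np$ with $0\le s<p$, then the coordinate $-j$ is $f^s\psi_{n-i}\theta_{n-i+1}\cdots\theta_n$. Its Lipschitz constant is thus at most $C_pe^{-j\chi}$, with $C_p$ independent of $\psi_0$.

Let $\mc D$ be the set of all maps $\hat\psi:Q\to Y^{-\mathbb N_0}$ that obey these Lipschitz bounds and whose zeroth coordinate satisfies $\|D\psi\|\le1$ and $[D\psi]_\beta\le1$. We have the interpolation inequality
\[
\|D\psi\|_\infty\le C\big(s^{-1}\|\psi\|_\infty+s^\beta[D\psi]_\beta\big)\qquad(0<s\le1).
\]
Together with the Arzel\`a--Ascoli theorem, it shows that $\mc D$ is compact for uniform convergence, and that $\hat\psi\mapsto\psi$ is continuous from $\mc D$ to $C^1(Q,X)$. Let $\mc G$ be the compact set of those $\hat\psi\in\mc D$ that take values in $\hat\Lambda$ and satisfy $\max_Qm(D\psi)\ge\eps/L$. It does not depend on $\psi_0$.

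Let $\varphi\ge0$ be continuous on $Y^{-\mathbb N_0}$, and put $\xi_n=\varphi(\hat\psi_n(t_n))$. The $\sigma$-algebra $\mc F_{n+M}$ determines $\hat\psi_n$, and it determines $t_n$ up to $\sqrt k\,\eta^M$. So $\xi_n-\mathbb E(\xi_n|\mc F_{n+M})\to0$ as $M\to\infty$, uniformly in $n$ and $t$. For fixed $M$, the variables $\mathbb E(\xi_n|\mc F_{n+M})-\mathbb E(\xi_n|\mc F_n)$ are bounded martingale differences along each residue class modulo $M$. Their averages therefore tend to $0$ almost surely. With \eqref{E:density}, this gives almost surely
\begin{equation}\label{E:lln}
\liminf_{N\to\infty}\frac1N\sum_{n<N}\Big(\varphi(\hat\psi_n(t_n))-\frac1\Delta\int_Q\varphi\circ\hat\psi_n\,du\Big)\ge0 .
\end{equation}
By separability, \eqref{E:lln} holds almost surely for all such $\varphi$ at once.

Take $t$ satisfying \eqref{E:lln} and Lemma \ref{L:good}. Choose a sequence of $N$ that realizes the upper density in that lemma, and along which
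\[
\frac1N\sum_{n<N}\delta_{\hat\psi_n}\to P_0,\qquad\frac1N\sum_{n<N}\delta_{\hat\psi_n(t_n)}\to\hat\nu .
\]
Since $\psi_0$ is attracted uniformly, $P_0$ is carried by maps into $\hat\Lambda$. The condition $\max m(D\psi)\ge\eps/L$ is closed, so $P_0(\mc G)\ge c_*$.

The measure $\hat\nu$ lives on $\hat\Lambda$ and is $\hat f^p$-invariant. The average $\hat\mu=\frac1p\sum_{s<p}\hat f^s_*\hat\nu$ is the lift of an empirical measure of $\psi_0(t)$. By \eqref{E:lln}, inequality \eqref{E:gibbs} holds with $P=(p\Delta)^{-1}P_0|_{\mc G}$. The last assertion follows from $\supp P\subset\supp P_0$.
\end{proof}

\subsection{Gibbs measures}

\begin{lemma}\label{L:decomp}
Let $\mu$ be invariant, and let $P\ne0$ be a measure on unstable $k$-discs of rate $\chi$ satisfying \eqref{E:gibbs}. Then a positive proportion of the ergodic components of $\mu$ are $k$-Gibbs of rate $\chi$, with witnesses carried by $\supp P$.
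\end{lemma}

\begin{proof}
All points of an unstable disc are backward asymptotic. So, for $P$-a.e.\ $\hat\psi$, they are all backward generic for the same ergodic measure $e(\hat\psi)$. Disintegrate $P=\int P_e\,d\tau(e)$ over this map, and let $\hat\mu=\int e\,d\tau'(e)$ be the ergodic decomposition.

Restrict \eqref{E:gibbs} to the points that are backward generic for some member of a Borel set $A$ of ergodic measures. This gives
\[
\int_Ae\,d\tau'\ge\int_A\Big(\int\hat\psi_*\Leb\,dP_e\Big)d\tau .
\]
Hence $\tau\le\tau'$. Testing against a countable dense set of nonnegative continuous functions, we obtain $e\ge\frac{d\tau}{d\tau'}(e)\int\hat\psi_*\Leb\,dP_e$ for $\tau'$-a.e.\ $e$. The derivative $d\tau/d\tau'$ is positive on a set of positive $\tau'$-measure.
\end{proof}

\begin{lemma}\label{L:gibbs}
Let $\mu$ be $k$-Gibbs of rate $\chi$. Then $\lambda_k\ge\chi$. If $\lambda_{k+1}\le0$, then $\mu$ is an SRB measure, and its conditional measures on every measurable partition subordinate to $W^u$ are absolutely continuous.
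\end{lemma}

\begin{proof}
Let $P$ be a witness. For $P$-a.e.\ $\hat\psi$, the point $\hat\psi(u)$ is regular in the sense of Proposition \ref{P:pesin} for a.e.\ $u$. By part (b) of that proposition, $\hat\psi$ is a continuous map into a single unstable manifold. It is a $C^1$ map into that manifold, because $\psi$ is $C^1$.

Differentiating the coordinates of $\hat\psi$, we see that every vector in the range of $D\psi(u)$ has a backward orbit under $Df$ of size $O(e^{-n\chi})$. This range has dimension $k$ on a nonempty open set $O_\psi$. By Proposition \ref{P:pesin}(a), $\lambda_k\ge\chi$.

If $\lambda_{k+1}\le0$, the unstable manifolds have dimension $k$, so $\hat\psi$ is a local diffeomorphism on $O_\psi$. Put
\[
\nu=\sum_{n\in\mathbb Z}2^{-|n|}\hat f^n_*\int\hat\psi_*(\Leb|_{O_\psi})\,dP .
\]
Then $\nu\ll\hat\mu$. If $\nu(Z)=0$, the invariant set $\bigcup_n\hat f^nZ$ does not have full $\hat\mu$-measure, so it is null. Thus $\nu$ is equivalent to $\hat\mu$. It is an integral of measures each of which is absolutely continuous on one unstable manifold. This gives the SRB property.

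For a subordinate partition, almost every atom has nonempty interior in its unstable manifold, and each manifold contains only countably many such atoms. So $\nu$ is also an integral of absolutely continuous measures each carried by one atom. The conditional measures of $\nu$, and hence those of $\hat\mu$, are therefore absolutely continuous.
\end{proof}

\subsection{Conclusion of the proof}

Apply Proposition \ref{P:limit} for all $p_0$ and all rational $\chi'>\chi$. Together with Lemmas \ref{L:decomp} and \ref{L:gibbs}, this proves Theorem \ref{T:exist}(a).

For (b), let $E^u$ be the Oseledets bundle of the positive exponents, and put $a_p=\log m(Df^p|_{E^u})$. The logarithm of the Jacobian of $Df|_{E^u}$ is bounded above and has positive Birkhoff averages, so it is integrable. Hence $a_1$ is integrable too. The sequence $a_p$ is superadditive, and Kingman's theorem gives $\frac1p\int a_p\,d\hat\mu\to\lambda_k$.

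For some $p$, then, the Birkhoff average of $a_p/p$ under $\hat f^p$ exceeds $\chi$ on a set $Z$ of positive measure. We may assume that $Z$ consists of regular points lying over $B(\mu)$. By Definition \ref{D:SRB}, $Z$ has positive volume in some unstable manifold. This manifold is tangent to $E^u$ at its regular points, so a suitable coordinate cube in it projects to the required disc. \qed

\section{Proof of Theorems \ref{T:basin}, \ref{T:finite} and \ref{T:flow}}\label{S:basins}

\subsection{Absolute continuity}

We need a form of the absolute continuity of stable manifolds that allows non-injective maps. The covering argument below follows the classical pattern; compare \cite{PuSh,LLL1,BY2}.

Fix $q\ge1$, $\gamma>0$ and $\ell\ge1$. For $x\in\Lambda$ write $x_j=f^jx$ and $A_j=Df_{x_j}$. Call $x$ {\it good} if, for $j\ge0$, there are splittings $X=E_j\oplus F_j$ with $\dim E_j=q$, numbers $\ell_j$, and norms $|v|_j=\max\{|v^E|_j,|v^F|_j\}$, with the following properties:
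\begin{itemize}
\item $A_jE_j=E_{j+1}$ and $A_jF_j\subset F_{j+1}$;
\item in these norms, $\|(A_j|_{E_j})^{-1}\|\le e^{\gamma/2}$ and $\|A_j|_{F_j}\|\le e^{-2\gamma}$;
\item $\frac12|v|\le|v|_j\le\ell_j|v|$ and $\ell_j\le\ell e^{\beta\gamma j/2}$;
\item the set $\{j:\ell_j\le\ell\}$ has lower density at least $\frac12$.
\end{itemize}
A {\it graph of size $\rho$ at $x$} is a set $\{x+\xi+G(\xi):\xi\in E_0,\ |\xi|_0\le\rho\}$, where $G$ is a $C^1$ map into $F_0$ with $\|DG\|_0\le\frac12$ and $|G(0)|_0\le\rho/2$. We write $\vol$ for $q$-dimensional Hausdorff measure, and $W^s(K)$ for the set of points forward asymptotic to a point of $K$.

\begin{lemma}\label{L:ac}
There are $\rho_0,c>0$ with the following property. Let $0<4\ell\rho\le\rho_0$, and let $D,D'$ be compact embedded $C^1$ discs of dimension $q$. Let $K\subset D$ be a compact set of good points on which the numbers $\ell_j$ are Borel functions. Suppose that for each $x\in K$
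\begin{itemize}
\item $D\cap\{x+z:|z|_0\le4\ell\rho\}$ is a graph of size $4\ell\rho$ at $x$, and
\item $D'$ contains a graph of size $\rho$ at $x$.
\end{itemize}
Then $D'\cap W^s(K)$ contains a Borel set of volume at least $c\,\vol(K)$.
\end{lemma}

\begin{proof}
{\it Step 1: orbit segments.} Let $x$ be good, and put $N_j(z)=f(x_j+z)-x_{j+1}-A_jz$. For $|z|\le2\rho_0e^{-\gamma j}$ we have, in the norms above,
\[
\|DN_j(z)\|\le\omega_j:=C\ell\rho_0^\beta e^{-\beta\gamma j/2}.
\]
We choose $\rho_0$ so that $\sum_j\omega_j$ is small in terms of $\gamma$ and $q$. A sequence $(x_j+z_j)_{0\le j\le n}$ is an orbit exactly when, for $0\le j<n$,
\begin{equation}\label{E:LP}
z_{j+1}^F=A_jz_j^F+N_j(z_j)^F,\qquad z_j^E=A_j^{-1}\big(z_{j+1}^E-N_j(z_j)^E\big).
\end{equation}

Given a graph $G$ of size $s\le\rho_0$, add the conditions $z_0^F=G(z_0^E)$ and $z_n^E=\xi$, where $|\xi|_n\le se^{-\gamma n}$. Use the norm $\|z\|=\max_je^{\gamma j}|z_j|_j$. The right hand sides have Lipschitz constants at most $\frac12$, $e^\gamma(e^{-2\gamma}+\omega_j)$ and $e^{\gamma/2}(e^{-\gamma}+\omega_j)$. They thus define a contraction of the ball $\|z\|\le s$. Its fixed point depends in a $C^1$ way on $\xi$. Let $B_n(x,G,s)$ be the compact set of initial points $x+z_0$ obtained as $\xi$ varies.

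Suppose that $G(0)=0$ and that an orbit starts on the graph and satisfies $|z_j|\le2\rho_0e^{-\gamma j}$ for $j\le n$. Then the same bounds give
\begin{equation}\label{E:apriori}
\|z\|\le e^{\gamma n}|z_n^E|_n .
\end{equation}

{\it Step 2: volumes.} Along these orbits, the iterated tangent planes of the graph are graphs over $E_j$ of slope at most $\frac12$, because $(\frac12e^{-2\gamma}+\omega_j)/(e^{-\gamma/2}-\omega_j)\le\frac12$. Hence the derivative of $z_0^E\mapsto z_n^E$ is a product of factors $A_j|_{E_j}(I+O(\omega_j))$. Its determinant is within a factor $2$ of that of $Df_x^n|_{E_0}$. Let $J_n(x)$ be the volume expansion of the latter map. If $\ell_n\le\ell$, then
\begin{equation}\label{E:vol}
\vol\,B_n(x,G,s)\asymp(se^{-\gamma n})^q/J_n(x),
\end{equation}
with constants depending only on $q$ and $\ell$.

{\it Step 3: covering.} Let $G_x$ and $G_x'$ be the graphs at $x$ in $D$ and $D'$. Put $K_n=\{x\in K:\ell_n(x)\le\ell\}$. By Fatou's lemma, $\limsup_n\vol(K_n)\ge\frac12\vol(K)$.

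Choose a maximal disjoint family of sets $B_n(x^i,G'_{x^i},\rho)$ with $x^i\in K_n$. It is finite by \eqref{E:vol}. Let $Z_n\subset D'$ be its union. For $x\in K_n$, the set $B_n(x,G_x',\rho)$ meets a member of the family, say the one attached to $x^i$. Then $|f^jx-f^jx^i|\le4\rho e^{-\gamma j}$ for $j\le n$. In particular $x$ lies on the graph $G_{x^i}$, and \eqref{E:apriori} shows that $x\in B_n(x^i,G_{x^i},4\ell\rho)$. By \eqref{E:vol}, $\vol(K_n)\le C\vol(Z_n)$.

Thus $Z=\limsup_nZ_n$ has volume at least $c\,\vol(K)$. Let $y\in Z$. For infinitely many $n$ there is $x\in K$ with $|f^jy-f^jx|\le2\rho e^{-\gamma j}$ for $j\le n$. Since $K$ is compact, a single $x\in K$ satisfies this for all $j$.
\end{proof}

\begin{lemma}\label{L:stable}
Let $\mu$ be an invariant measure with a.e.\ constant exponents, exactly $q\ge1$ of which are nonnegative, and let $E^{cu}$ be the corresponding Oseledets bundle. Let $\hat\Psi:[0,1]^q\to\hat\Lambda$ be continuous, with $\Psi=\hat\Psi(\cdot)_0$ of class $C^1$. Suppose that, for $u$ in a set $A$ of positive measure, $\hat\Psi(u)$ is regular and the range of $D\Psi(u)$ is $E^{cu}(\hat\Psi(u))$.

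Then there are $c>0$ and an open set $\mc N\subset C^1([0,1]^q,X)$, containing $\Psi$ and an injective affine map, such that every $\Psi'\in\mc N$ sends a set of measure at least $c$ into $W^s(\Psi(A))$.
\end{lemma}

\begin{proof}
Choose $\gamma>0$ with $\lambda_{q+1}<-2\gamma$. By Proposition \ref{P:pesin}(a) and Birkhoff's theorem, there are $\ell$ and a compact set $A_0\subset A$ of positive measure such that $\Psi(u)$ is good for $u\in A_0$, with $E_0$ equal to the range of $D\Psi(u)$. Let $u_0$ be a density point of $A_0$ in the open cube.

Choose $\delta$ small in terms of $\ell$ and $m(D\Psi(u_0))$. Let $B$ be a closed ball about $u_0$ on which $\|D\Psi-D\Psi(u_0)\|<\delta$. Any $C^1$ map $\Psi'$ with $\sup_B\|D\Psi'-D\Psi(u_0)\|<\delta$ embeds $B$, with uniform bi-Lipschitz bounds. By the inverse function theorem, its image is a graph of slope at most $\frac12$ over $E_0(\Psi(u))$, for each $u\in A_0\cap B$.

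Now take $\rho$ much smaller than the radius of $B$, and $\delta'$ much smaller than $\rho$. Let $\mc N$ be the set of those $\Psi'$ as above that also satisfy $|\Psi'(u_0)-\Psi(u_0)|<\delta'$. It contains $\Psi$ and the affine map tangent to $\Psi$ at $u_0$. Lemma \ref{L:ac} applies to $D=\Psi(B)$, $D'=\Psi'(B)$ and $K=\Psi(\{u\in A_0:|u-u_0|\le\delta'\})$.
\end{proof}

\subsection{Proof of Theorem \ref{T:basin}}

Let $\mu$ be an ergodic hyperbolic SRB measure with $k$ positive exponents. By Definition \ref{D:SRB}, some disc in an unstable manifold contains a positive measure set of regular points lying over $B(\mu)$. Lemma \ref{L:stable} gives an open set of $C^1$ discs, including affine ones, that meet $B(\mu)$ in positive measure. This proves observability. The space $C^1(Q,X)$ is separable, and one disc can meet only countably many disjoint basins in positive measure. This proves countability, and hence (b).

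Lemmas \ref{L:gibbs} and \ref{L:stable} also give the following.
\begin{itemize}
\item[$(*)$] Let $e$ be $k$-Gibbs with $\lambda_{k+1}<0$, and let $P_e$ be a witness. For $P_e$-a.e.\ $\hat\psi$ there are $c>0$ and a $C^1$ neighborhood $\mc N$ of $\psi$ such that $\Leb\{u:\psi'(u)\in B(e)\}\ge c$ for all $\psi'\in\mc N$.
\end{itemize}

To prove (a), let $\mc B$ be the union of the basins of all such measures $e$. There are countably many of them, so $\mc B$ is Borel. It suffices to work in the setting of Section \ref{SS:emp}, for rational $\chi<\chi'$, all $p_0$, and points with $\lambda^{(p_0)}>\chi'$. Put $Z=\psi_0^{-1}\mc B$. The atoms of $\mc F_n$ shrink to points, so $\mathbb E(1_Z|\mc F_n)\to1_Z$ almost surely. Since $\mc B$ is invariant, \eqref{E:density} gives
\[
\mathbb E(1_Z|\mc F_n)\ge\Delta^{-1}\Leb\{u:\psi_n(u)\in\mc B\}.
\]

Take a typical $t$ that satisfies the hypotheses, and let $P$ be given by Proposition \ref{P:limit}. By Lemma \ref{L:decomp} and $(*)$, some $\hat\psi\in\supp P$ has a neighborhood $\mc N$ as in $(*)$. Then $\psi_n\in\mc N$ for infinitely many $n$. So $\limsup_n\mathbb E(1_Z|\mc F_n)(t)\ge c/\Delta>0$, and therefore $t\in Z$. \qed

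\subsection{Proof of Theorem \ref{T:finite}}

Let $\mc S$ be the set of $k$-Gibbs measures $\mu$ for which some $k$-disc has a positive measure set of points in $B(\mu)$ with $\lambda^{(p_0)}>\chi$. By the proof of Theorem \ref{T:basin}, it suffices to show that $\mc S$ is finite.

Suppose that $\mu_1,\mu_2,\dots\in\mc S$ are distinct. Apply Proposition \ref{P:limit}, with $\chi$ in the role of $\chi'$, at a typical point of each of these sets. The only empirical measure of the $i$-th point is $\mu_i$. So $\mu_i$ has a witness $P_i$ of mass between $c$ and $1$ on a compact set $\mc G$, where $c$ and $\mc G$ do not depend on $i$.

Pass to a subsequence with $\hat\mu_i\to\hat\mu$ and $P_i\to P$. Then $P\ne0$, and \eqref{E:gibbs} holds in the limit. By Lemma \ref{L:decomp} and $(*)$, there are a $k$-Gibbs measure $e$ and an open set $\mc N$ with $P(\mc N)>0$, such that every disc in $\mc N$ meets $B(e)$ in positive measure.

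For large $i$ we have $P_i(\mc N)>0$. But almost every point of $P_i$-almost every disc lies in $B(\mu_i)$. Hence $\mu_i=e$ for all large $i$, a contradiction. \qed

\subsection{Proof of Theorem \ref{T:flow} and Corollary \ref{C:curve}}

For an $f$-invariant measure $e$, put $\bar e=\int_1^2\phi^s_*e\,ds$. If $e$ is $f$-ergodic, then $\bar e$ is ergodic for the semiflow, and its basin contains $B(e)$.

The semiflow lifts to a flow $\hat\phi^s$ on $\hat\Lambda$. Since $\phi^{3-s}\phi^s=f^3$, the maps $\phi^s$, $1\le s\le2$, preserve exponents, Oseledets bundles and unstable manifolds. They therefore preserve the SRB property. Since $\phi^1\Lambda=\Lambda$, the velocity $V(x)=\frac d{ds}\phi^s(x)|_{s=0^+}$ is defined and bounded on $\Lambda$, and $Df_xV(x)=V(fx)$.

Let $e$ be $k$-Gibbs with $\lambda_{k+2}<0$. It is not a Dirac mass, so $V\ne0$ almost everywhere. By recurrence, $V$ has exponent $0$. As $\lambda_k>0$, it follows that $\lambda_{k+1}=0$ and $E^{cu}=E^u\oplus\R V$. By Lemma \ref{L:gibbs}, $e$ is an SRB measure, and hence so is $\bar e$.

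For $P_e$-a.e.\ $\hat\psi$, the map $\hat\Psi(u,s)=\hat\phi^{1+s}\hat\psi(u)$ on $Q\times[0,1]$ satisfies the hypotheses of Lemma \ref{L:stable} for $\bar e$, with $q=k+1$. We can take $A$ to lie over the basin of $\bar e$. If $\psi'$ is $C^1$ close to $\psi$, then $\Psi'(u,s)=\phi^{1+s}\psi'(u)$ is $C^1$ close to $\Psi$. The basin of $\bar e$ is invariant under the semiflow, so Fubini's theorem gives $(*)$ with this basin in place of $B(e)$.

As before, there are only countably many such measures $\bar e$, and the proof of Theorem \ref{T:basin}(a) applies unchanged. In the proof of Theorem \ref{T:finite}, the empirical measure $\nu_i$ given by Proposition \ref{P:limit} now satisfies $\bar\nu_i=\mu_i$. The basin of $\mu_i$ is invariant under the semiflow and has full $\mu_i$-measure, so it has full $\nu_i$-measure. This is all that the proof uses. Theorem \ref{T:flow} follows.

The first assertion of Corollary \ref{C:curve} is the case $k=1$ of these results. For the second, let $\mu$ be an ergodic SRB measure with $\lambda_1>\chi$. It has exactly one positive exponent. By Definition \ref{D:SRB}, some unstable curve has a positive measure set of points in the basin of $\mu$ with $\lambda^{(1)}=\lambda_1>\chi$. So $\mu$ belongs to the finite list for $p_0=1$. \qed

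\section{Proof of Theorem \ref{T:dom}}\label{S:dom}

\subsection{Subdivision along a dominated splitting}

The inequality $\chi>R/r$ was used only in Proposition \ref{P:sub}. To prove Theorem \ref{T:dom}(a), we establish that proposition for every $\chi>0$, with its part (a) restricted to aligned points. Here $C$ depends only on $k$ and $\max\|\pi_x\|$. We choose a small number $a_0$ in terms of these, then $p$ large, and then $\eps$ small.

Call a linear map $B:\R^k\to X$ {\it normalized} if $|u|\le|Bu|\le\sqrt k|u|$. By John's theorem, every $k$-plane is the range of such a map. Let $\mc C$ consist of the maps $\psi$ whose forward $g$-images all lie within $\eps$ of $\Lambda$, and for which there are $\rho\in(0,\eps]$, a normalized $B$, and $x\in\Lambda$ with
\[
|x-\psi(0)|\le\eps,\qquad\|D\psi-\rho B\|_\infty\le a_0\rho,\qquad[D\psi]_\beta\le a_0\rho,\qquad\|(I-\pi_x)B\|\le a_0 .
\]
Part (a) holds at aligned points: take $n$ large, and restrict $g^n\sigma$ to a small parallelepiped adapted to its derivative.

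Let $\psi\in\mc C$, and put $A=Dg_x$ and $m=m(A|_{E_x})$. By domination, $\|A|_{F_x}\|\le\tau m$, where $\tau\to0$ as $p\to\infty$. The map $\Phi=\rho^{-1}\pi_x(\psi-\psi(0))$ is a $C$-bi-Lipschitz embedding of $Q$ in $E_x$, with $[D\Phi]_\beta\le C$. We can write
\[
g\psi=g\psi(0)+\rho(A\Phi+W),\qquad\|DW\|_\infty+[DW]_\beta\le C\tau m+O_p(\eps^\beta).
\]
For fixed $p$, the number $m$ is bounded below on $\Lambda$. So the last bound is at most $C\tau m$ once $\eps$ is small. In particular $m(D(g\psi))\le C\rho m$ on $Q$.

Let $B':\R^k\to E_{gx}$ be normalized, and put $b=\min\{\eta m/C_1,\eps/\rho\}$, where $C_1$ is a large constant. Consider the dyadic cubes of side $b2^{-j}$, $j\ge0$, contained in the open set $(B')^{-1}A\Phi(\mathrm{int}\,Q)$. For each maximal such cube $I$, let $a_I:Q\to I$ be the homothety and put
\[
\theta=(A\Phi)^{-1}B'a_I .
\]
These maps form a tiling. They satisfy $\|D\theta\|+[D\theta]_\beta\le C|I|/m\le\eta$ and $[\log|\det D\theta|]_\beta\le C$. Moreover
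\[
g\psi\theta=g\psi(0)+\rho(B'a_I+W\theta),\qquad\|D(W\theta)\|_\infty+[D(W\theta)]_\beta\le C\tau|I| .
\]
Thus $g\psi\theta$ satisfies the two middle inequalities in the definition of $\mc C$, with $\rho'=\rho|I|\le\eps$ and $B'$. A point $x'\in\Lambda$ within $\eps$ of $g\psi\theta(0)$ is within $O_p(\eps)$ of $gx$. So the last inequality follows from the uniform continuity of $\pi$. This proves (b).

If $|I|=b2^{-j}$, then
\[
m(D(g\psi\theta))\ge\tfrac12\rho|I|\ge C^{-1}2^{-j}\min\{\eps,\eta\,m(D(g\psi))\},
\]
and we put $\delta(\theta)=C^{-1}2^{-j}$. If $j\ge1$, maximality places $I$ within $C|I|$ of the boundary of the open set. Then $\theta(Q)$ lies within $C2^{-j}$ of $\partial Q$. Since the distortion is bounded, the cubes of generation $j$ satisfy $\sum\sup|\det D\theta|\le C2^{-j}$. The sum in (c) is therefore at most $C\sum_j2^{-3j/4}$. This proves Theorem \ref{T:dom}(a).

\subsection{Existence and finiteness}

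Suppose that $E$ is uniformly expanded. Then there are $p_0$ and $\chi>0$ such that $\lambda^{(p_0)}>\chi$ at every aligned point of every $k$-disc.

Under the hypothesis of (b), every ergodic measure has exactly $k$ positive exponents, and $E^u=E$. A small unstable disc through a regular point lies in $\Lambda$ and is transverse to $F$. By domination it is aligned everywhere. Theorem \ref{T:exist}(a), in the form just proved, gives an SRB measure.

Now let $\Lambda$ be uniformly hyperbolic. All ergodic measures have $\lambda_{k+1}<0$, so the dominated form of Theorem \ref{T:finite} gives finitely many basins covering almost all aligned points. The proof of Proposition \ref{P:pesin}(b) applies at every $\hat x\in\hat\Lambda$ with constant $\ell$. It gives local unstable manifolds $W(\hat x)$ of uniform size, tangent to $E$. Thus the complement of the basins is null in every unstable manifold. So every SRB measure is a convex combination of the measures in the finite list, all of which are $k$-Gibbs.

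\subsection{Uniqueness and mixing}

Let $f|_\Lambda$ be transitive, and let $\mu_1,\mu_2$ be ergodic SRB measures. Since $\mu_i$ is $k$-Gibbs, there is an embedded disc $D_i\subset\Lambda$, tangent to $E$, almost all of whose points lie in $B(\mu_i)$.

All points of $\Lambda$ are good, with common constants, and $E$ is continuous. So an interior point of $D_i$ has a neighborhood $V_i$ in $\Lambda$ with the following property. Lemma \ref{L:ac} applies, in both directions, to $D_i$ and any $W(\hat y)$ with $y_0\in V_i$, for compact sets $K\subset V_i$.

By transitivity there are $\hat y$ with $y_0\in V_1$ and $n$ such that $f^ny_0\in V_2$, and such that the preimage $W_n\subset W(\hat y)$ of $W(\hat f^n\hat y)$ lies in $V_1$. Lemma \ref{L:ac} shows that $W(\hat f^n\hat y)$ meets $B(\mu_2)$ in positive measure. Hence so does $W_n$. A second application shows that $D_1$ meets $B(\mu_2)$ in positive measure. Thus $\mu_1=\mu_2$.

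Finally let $f|_\Lambda$ be topologically mixing, and let $\mu$ be the SRB measure, with witness $P$. Every iterate of $f$ is transitive, so it has a unique SRB measure, and that measure is ergodic. Hence $\hat\mu$ is ergodic for all iterates of $\hat f$.

Let $\mc A$ be the $\hat f$-invariant $\sigma$-algebra of sets that, modulo null sets, are both unions of stable sets and unions of unstable sets. By a theorem of Coud\`ene \cite{Co}, for $h\in L^2(\hat\mu)$ every weak accumulation point of $h\circ\hat f^n$ is $\mc A$-measurable. So it suffices to show that $\mc A$ is trivial.

Let $\varphi$ be a function generating $\mc A$. On a set $\Omega$ of full measure, $\varphi$ is constant along stable sets and along unstable sets. For $P$-a.e.\ $\hat\psi$, almost all points of the disc lie in $\Omega$, and $\varphi$ takes a single value on them. Fix a typical $\hat\psi\in\supp P$, and apply Lemma \ref{L:stable} with $\hat\psi(A)\subset\Omega$. It shows that this value is the same for $P$-a.e.\ disc near $\hat\psi$.

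By \eqref{E:gibbs}, $\varphi$ is constant on a set of positive measure. So $\mc A$ has an atom. Some iterate of $\hat f$ fixes this atom, which therefore has full measure. \qed

\section{Sharpness of the Hypotheses}\label{S:examples}

\subsection{The threshold}

We use a product of interval maps of the kind constructed by Burguet \cite{Bu1}. Fix $1<r<\infty$ and a large $n_0$. Place consecutive intervals $I_n$ of length $n^{-2}$, $n\ge n_0$, in $[\frac12,\frac45]$. Cut $I_n$ into $N_n=\lfloor4^{n/r}n^{-5}\rfloor$ equal subintervals.

On each subinterval, let $h$ vanish near the endpoints and map the central part, of relative length $1-n^{-2}$, affinely onto $4^{-n}I_{n+1}$. This can be done with $C^r$ norm $O(4^{-n}(n^4N_n)^r)$, which tends to $0$. Put $h(x)=4x$ on $[0,\frac15]$, and extend $h$ to a bounded $C^r$ map of $\R$ with $|h'|\le4$.

A central part in $I_n$ is mapped affinely onto $I_{n+1}$ in $n+1$ steps, with slope comparable to $N_n$. Let $K\subset I_{n_0}$ be the set of points that land in a central part of every $I_n$. It has measure $|I_{n_0}|\prod_n(1-n^{-2})>0$. Points of $K$ have empirical measure $\delta_0$ and exponent $(\log4)/r$. Moreover $|h'(h^jx)|$ does not depend on $x\in K$.

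Let $f=h\times\dots\times h$ on $\R^k$, with its global attractor. Then $R=\log4$. On the positive measure set $K^k$ we have $\lambda(\sigma,\cdot)=R/r$, where $\sigma$ parametrizes $I_{n_0}^k$. The only empirical measure of these points is a Dirac mass, which is not $k$-Gibbs. So Theorem \ref{T:exist}(a) fails for every positive $\chi<R/r$.

\subsection{Singular values do not suffice}

On the cylinder $(\R/4\pi\mathbb Z)\times\R$, put $H=\frac12y^2-\cos x-1$ and consider
\[
\dot x=y,\qquad\dot y=-\sin x-yH,\qquad\text{so that}\quad\dot H=-y^2H .
\]
Modify the field for large $|y|$, keeping $H$ decreasing there, and add a source at each end. This gives a $C^\infty$ flow on $S^2$, whose time-one map we call $\varphi$. All invariant measures are carried by the six equilibria. Four are sources. The other two are the saddles $z_\pm=(\pm\pi,0)$, with eigenvalues $\pm1$.

An orbit in the open set $Z=\{|x|<\pi,\ -2<H<0\}$ passes alternately near $z_+$ and $z_-$. Each passage increases $\log(1/|H|)$ by $8+o(1)$ and lasts a time $(1+o(1))\log(1/|H|)$. So the $n$-th passage lasts $(8+o(1))n$, and the empirical measures converge to $\frac12(\delta_{z_+}+\delta_{z_-})$.

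Let $\gamma_s$ be the geodesic flow on the unit tangent bundle $N$ of a closed surface of curvature $-1$. Fix $T>\log\max\|D\varphi\|$. Let $a_\pm\ge0$ be smooth functions on $S^2$ such that $a_\pm=T$ near $z_\pm$ and $a_\pm=0$ near the other equilibria. Define a $C^\infty$ diffeomorphism of $S^2\times N\times N$ by
\[
f(z,v,w)=\big(\varphi(z),\gamma_{a_+(z)}v,\gamma_{a_-(z)}w\big).
\]

Every ergodic measure lies over an equilibrium and has at most two positive exponents. At least one of these comes from the base, so the fibre is a null set in every unstable manifold. Hence $f$ has no SRB measure. On the other hand, let $\sigma$ be a product of two unstable curves in the fibre over a point of $Z$. Then
\[
\lim_{n\to\infty}\frac1n\log m\big(D(f^n\sigma)(t)\big)=\frac T2>0\qquad\text{for all }t .
\]
So this limit cannot replace $\lambda(\sigma,t)$ in Theorem \ref{T:exist}. Taking a single unstable curve shows that the condition $\lambda_{k+1}\le0$ cannot be dropped either. A product with Bowen's eye is used for that purpose in \cite{BB}.

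Put $\Sigma^k(x)=\limsup\frac1n\log\|\wedge^kDf^n_x\|$. Burguet's conjecture, as stated in \cite[\S1.2]{BB}, concerns $C^\infty$ diffeomorphisms with $\Sigma^k>\Sigma^{k-1}\ge0$ on a set of positive volume. It asserts that some ergodic measure has at least $k$ positive exponents, and has entropy at least the sum of its $k$ smallest positive exponents.

On the open set $Z\times N\times N$ we have
\[
0\le\Sigma^1\le\max\{T/2,\ \log\max\|D\varphi\|\}<T\le\Sigma^2 .
\]
An ergodic measure over a saddle has entropy at most $T$, and its positive exponents are $T$ and $1$. An ergodic measure over a source has entropy $0$. So the conjecture fails for $k=2$.

\appendix

\section{Lyapunov Norms and Unstable Manifolds}

\begin{prop}\label{P:pesin}
Let $\mu$ be an invariant measure on $\Lambda$ with a.e.\ constant exponents. There is an invariant Borel set of full $\hat\mu$-measure, whose points are called {\bf regular}, on which the following holds.

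{\rm(a)} Let $q\ge0$, let $\lambda_{q+1}<a<b<\lambda_q$ with $\lambda_0=\infty$, and let $\eps>0$. There is a measurable splitting $X=E(\hat x)\oplus F(\hat x)$, depending only on $q$, with $\dim E=q$, $DfE=E\circ\hat f$ and $DfF\subset F\circ\hat f$. There are also a Borel function $\ell\ge1$ and norms $|v|_{\hat x}=\max\{|v^E|_{\hat x},|v^F|_{\hat x}\}$ such that, in these norms,
\[
\|(Df|_E)^{-1}\|\le e^{-b},\qquad\|Df|_F\|\le e^a,
\]
and
\[
\tfrac12|v|\le|v|_{\hat x}\le\ell(\hat x)|v|,\qquad e^{-\eps}\le\ell(\hat f\hat x)/\ell(\hat x)\le e^\eps .
\]
A vector that has a backward orbit of size $O(e^{-bn})$ belongs to $E(\hat x)$.

{\rm(b)} Let $k\ge0$ be the number of positive exponents. Then $W^u(\hat x)$ is a second countable $C^r$ manifold of dimension $k$, immersed in $X$ by $\hat y\mapsto y_0$. It is tangent at $\hat x$ to the Oseledets space of the positive exponents, and $\hat f$ maps it diffeomorphically onto $W^u(\hat f\hat x)$. For any $C,\gamma>0$, the set of $\hat y$ with $|y_{-n}-x_{-n}|\le Ce^{-\gamma n}$ for all $n$ lies in a compact part of the manifold.
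\end{prop}

\begin{proof}
(a) The splitting is given by the Oseledets theorem for quasi-compact cocycles of non-injective operators over an invertible base \cite{FLQ}. The tempered bounds are in \cite[\S3]{BD}. The non-ergodic case follows by ergodic decomposition. For the norm one can take
\[
|v|_{\hat x}=\max\Big\{\sup_{n\ge0}e^{bn}|Df^{-n}v^E|,\ \sup_{n\ge0}e^{-an}|Df^nv^F|\Big\}.
\]
For the last assertion, take $\eps<b-a$. Then $|v^F|=O(e^{(a+\eps-b)n})$ for all $n$, so $v^F=0$.

(b) This is the Lyapunov--Perron argument. It appears in \cite{LL} for injective cocycles and in \cite{VR} for compact ones. We include it because it uses only (a).

Take $q=k$, $0<a<\gamma<b<\lambda_k$ and $\eps\ll\beta\gamma$. Consider sequences $z=(z_j)_{j\le0}$ with the norm $\|z\|=\sup_je^{\gamma|j|}|z_j|_{\hat f^j\hat x}$. The sequence $(x_j+z_j)$ is a backward orbit with $z_0^E=\xi$ exactly when it solves \eqref{E:LP} for all $j<0$, with this boundary value.

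On the ball $\|z\|\le\rho(\hat x):=c\,\ell(\hat x)^{-1/\beta}$ we have $\|DN_j\|\le\omega:=Cc^\beta$. The right hand sides of \eqref{E:LP} then have Lipschitz constants $e^{-\gamma}(e^a+\omega)$ and $e^{-b}(e^\gamma+\omega)$. Both are less than $1$ for small $c$. These maps are $C^r$ in $z$, since in their higher order terms the extra powers of $e^{-\gamma|j|}$ absorb the growth of $\ell(\hat f^j\hat x)$. So the solutions form a $C^r$ graph $W_\gamma(\hat x)$ over a ball in $E(\hat x)$, tangent to $E(\hat x)$ at $\hat x$. By C1), they lie in $\hat\Lambda$.

The shift multiplies $\|z\|$ by at most $e^{-\gamma}$, whereas $\rho$ changes by a factor of at most $e^{\eps/\beta}$. Thus $\hat f^{-1}$ maps $W_\gamma(\hat x)$ into $W_\gamma(\hat f^{-1}\hat x)$. This map is $C^r$ and has the left inverse $f$, so it is an embedding. The increasing union $\bigcup_n\hat f^nW_\gamma(\hat f^{-n}\hat x)$ is therefore a $k$-manifold contained in $W^u(\hat x)$.

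All backward orbits with $|y_{-n}-x_{-n}|\le Ce^{-2\gamma n}$ lie in a single member of this union. By uniqueness of the fixed point, the graphs for two values of $\gamma$ coincide over a ball whose radius decays subexponentially along the orbit of $\hat x$. So the union does not depend on $\gamma$. Letting $\gamma\to0$, we conclude that it equals $W^u(\hat x)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABV} J. F. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, {\em Invent. Math.} {\bf 140} (2000), 351--398.

\bibitem{BD} L. Backes and D. Dragi\v cevi\'c, Periodic approximation of exceptional Lyapunov exponents for semi-invertible operator cocycles, {\em Ann. Acad. Sci. Fenn. Math.} {\bf 44} (2019), 183--209.

\bibitem{BB} S. Ben Ovadia and D. Burguet, Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms, arXiv:2506.18238.

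\bibitem{BN} G. Binyamini and D. Novikov, The Yomdin--Gromov algebraic lemma revisited, {\em Arnold Math. J.} {\bf 7} (2021), 419--430.

\bibitem{BY1} A. Blumenthal and L.-S. Young, Entropy, volume growth and SRB measures for Banach space mappings, {\em Invent. Math.} {\bf 207} (2017), 833--893.

\bibitem{BY2} A. Blumenthal and L.-S. Young, Absolute continuity of stable foliations for mappings of Banach spaces, {\em Comm. Math. Phys.} {\bf 354} (2017), 591--619.

\bibitem{BV} C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting, {\em Israel J. Math.} {\bf 115} (2000), 157--193.

\bibitem{Bu1} D. Burguet, Entropy of physical measures for $C^\infty$ dynamical systems, {\em Comm. Math. Phys.} {\bf 375} (2020), 1201--1222.

\bibitem{Bu2} D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, {\em Invent. Math.} {\bf 235} (2024), 1019--1062.

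\bibitem{BuY} D. Burguet and D. Yang, SRB measures for mostly expanding partially hyperbolic diffeomorphisms via the variational approach, arXiv:2311.14433.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms, arXiv:2201.03165.

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, {\em Ann. of Math.} {\bf 195} (2022), 421--508.

\bibitem{Co} Y. Coud\`ene, On invariant distributions and mixing, {\em Ergodic Theory Dynam. Systems} {\bf 27} (2007), 109--112.

\bibitem{De} A. Delplanque, Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps, arXiv:2410.23021.

\bibitem{ER} J.-P. Eckmann and D. Ruelle, Ergodic theory of chaos and strange attractors, {\em Rev. Mod. Phys.} {\bf 57} (1985), 617--656.

\bibitem{FLQ} G. Froyland, S. Lloyd and A. Quas, A semi-invertible Oseledets theorem with applications to transfer operator cocycles, {\em Discrete Contin. Dyn. Syst.} {\bf 33} (2013), 3835--3860.

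\bibitem{VR} M. Ghani Varzaneh and S. Riedel, Oseledets splitting and invariant manifolds on fields of Banach spaces, arXiv:1912.07985.

\bibitem{Gr} M. Gromov, Entropy, homology and semialgebraic geometry, {\em Ast\'erisque} {\bf 145--146} (1987), 225--240.

\bibitem{LLL1} Z. Lian, P. Liu and K. Lu, SRB measures for a class of partially hyperbolic attractors in Hilbert spaces, arXiv:1508.03301.

\bibitem{LLL2} Z. Lian, P. Liu and K. Lu, Existence of SRB measures for a class of partially hyperbolic attractors in Banach spaces, arXiv:1603.01582.

\bibitem{LL} Z. Lian and K. Lu, Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space, {\em Mem. Amer. Math. Soc.} {\bf 206} (2010), no. 967.

\bibitem{LiuLu} P. Liu and K. Lu, A note on partially hyperbolic attractors: entropy conjecture and SRB measures, {\em Discrete Contin. Dyn. Syst.} {\bf 35} (2015), 341--352.

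\bibitem{LWY} K. Lu, Q. Wang and L.-S. Young, Strange attractors for periodically forced parabolic equations, {\em Mem. Amer. Math. Soc.} {\bf 224} (2013), no. 1054.

\bibitem{PS} Ya. B. Pesin and Ya. G. Sinai, Gibbs measures for partially hyperbolic attractors, {\em Ergodic Theory Dynam. Systems} {\bf 2} (1982), 417--438.

\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set, {\em Duke Math. J.} {\bf 133} (2006), 591--616.

\bibitem{PuSh} C. Pugh and M. Shub, Ergodic attractors, {\em Trans. Amer. Math. Soc.} {\bf 312} (1989), 1--54.

\bibitem{Vi} M. Viana, Dynamics: a probabilistic and geometric perspective, {\em Doc. Math.}, Extra Vol. ICM I (1998), 557--578.

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, {\em Israel J. Math.} {\bf 57} (1987), 285--300.

\bibitem{YC} Y. Yomdin and G. Comte, {\em Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. {\bf 1834}, Springer, 2004.

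\end{thebibliography}

\end{document}
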